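\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,cite,geometry,parskip}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pf}{\mathbf{P}}
\newcommand{\Ef}{\mathbf{E}}
\newcommand{\pc}{p_{\mathrm c}}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\Var}{Var}
\title{Condensation in majority dynamics on trees of even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study zero-temperature Glauber dynamics on the $d$-regular tree, started from independent spins which are positive with probability $p$. We show that for every even $d\geq4$ and every $p>\frac12$, each spin is eventually positive, and the time this takes has an exponential tail. The critical density is therefore exactly $\frac12$; the case $d=4$ settles a conjecture of Morris. The same holds for synchronous updates, and on random regular graphs of even degree any fixed bias leads to unanimity in logarithmic time. In the proof each vertex is given a uniform random location, and an update copies the location of middle rank from a sample of neighbours. We show that all the mass condenses at the point $\frac12$, by proving that no initial vertex can act as a hub.

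{\bf Keywords}: Glauber Dynamics, Majority Dynamics, Median Process, Fixation, Phase Transition
\end{abstract}

\section{Introduction}\label{sec:intro}

Zero-temperature Glauber dynamics is a basic model for a ferromagnet which has been cooled suddenly, and for the spread of opinions through a network. Every vertex of a graph $G$ carries a spin $\pm1$. At the rings of its own rate-one Poisson clock a vertex adopts the spin of the majority of its neighbours, tossing a fair coin if there is a tie. The initial spins are independent, and each is $+1$ with probability $p$. The system \emph{fixates at $+1$} if every vertex has spin $+1$ at all sufficiently large times, and the critical density is
\begin{equation}\label{pc}
\pc(G)=\inf\{p:\PP_p(\text{the system fixates at }+1)=1\}.
\end{equation}
Symmetry gives $\pc(G)\geq\frac12$. Equality means that an arbitrarily small initial advantage is enough for one opinion to take over.

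A folklore conjecture states that $\pc(\Z^d)=\frac12$ for $d\geq2$. Fontes, Schonmann and Sidoravicius \cite{FSS} proved that $\pc(\Z^d)<1$, and Morris \cite{Morris} that $\pc(\Z^d)\to\frac12$ as $d\to\infty$. The conjecture itself is open; see Gheissari and Sly \cite{GS} for a recent discussion.

The question has also been much studied on the $d$-regular tree $\T_d$, which describes the local structure of a random regular graph. Here equality can fail, since Howard \cite{Howard} showed that $\pc(\T_3)>\frac12$. Caputo and Martinelli \cite{CM} proved that $\pc(\T_d)\to\frac12$ as $d\to\infty$. For synchronous updates, Kanoria and Montanari \cite{KM} showed that the bias needed for consensus decays faster than any power of $d$, and gave lower bounds which are non-trivial for small odd degrees. Results on finite expanders and random regular graphs, such as those of Mossel, Neeman and Tamuz \cite{MNT} and G\"artner and Zehmakan \cite{GZ}, also need the degree to be large in terms of the bias. Morris \cite{Morris} pointed out that there was no $d\geq4$ for which it was known whether $\pc(\T_d)=\frac12$. The equality $\pc(\T_4)=\frac12$ appears, as a conjecture of Morris, among the open problems collected in 2026 in \cite[Appendix B.4]{QED}.

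Our language of condensation and hubs comes from a different subject. Haslegrave, Jordan and Yarrow \cite{HJY} studied preferential attachment graphs in which every vertex has a uniform random location, and a new vertex chooses from a sample according to the ranks of the locations, for example by taking the middle of three. Their key observation is that a choice based on ranks can be analysed one threshold at a time. At each threshold the limiting distribution function has to solve a fixed-point equation, and where it is forced to jump between solutions, mass condenses at a point. By also following the contribution of a single initial vertex, they show that a condensate may or may not be due to a persistent hub. Majority dynamics has a similar description in terms of ranks. This is the median process, introduced by Damron and Sen \cite{DS} on $\T_3$ and studied on other graphs by Amir, Baldasso and Beilin \cite{ABB}. Damron and Sen showed that on $\T_3$ the limiting distribution function is continuous, so there is no condensation.

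In this paper we prove that $\pc(\T_d)=\frac12$ for every even $d\geq4$, which amounts to complete condensation of the median process at $\frac12$. In outline our argument resembles that of \cite{HJY}: we fix a threshold, derive a limiting fixed-point equation, and examine what one initial vertex can contribute to it. The stochastic approximation theorems used there do not apply to our process, and we obtain the equation from the dissipation of energy instead. The equation has many non-trivial solutions, because neighbouring spins are dependent. The main new step is to show that none of them can be reached from independent spins with a bias. Such a limit would need a hub, meaning an initial vertex with non-negligible influence, and we rule out hubs using the geometry of the tree.

Section \ref{sec:model} describes the process and states the results, which are proved in Section \ref{sec:proofs}. The examples in Section \ref{sec:examples} show where our assumptions are needed.

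\section{Model and results}\label{sec:model}

\subsection{The model}

Fix an even integer $d=2k\geq4$. Let $V$ be the vertex set of $\T_d$, let $o$ be a fixed vertex, and write $B_R$ for the set of vertices within distance $R$ of $o$.

Every vertex $x$ has an initial location $U_x\sim\mathrm{Uni}[0,1]$ and a rate-one Poisson clock. Each ring of this clock is marked with a uniformly chosen neighbour of $x$, and all these choices are independent. Write $X_t(x)$ for the location held by $x$ at time $t$, with $X_0(x)=U_x$. When its clock rings, $x$ ignores the marked neighbour and copies the median of the locations held by the other $2k-1$. Thus for $d=4$ it copies the middle of three. Tracing back from $x$ at time $t$, each ring replaces one vertex by $d-1$ others. By comparison with a branching process, almost surely only finitely many rings are met, so the process is well defined.

For a threshold $p\in[0,1]$, set
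\[
\sigma_t(x)=\begin{cases}+1&\text{if }X_t(x)\leq p,\\-1&\text{otherwise.}\end{cases}
\]
The initial spins are independent and are $+1$ with probability $p$, and at a ring a vertex takes the majority spin of its unmarked neighbours. If $j$ of its $d$ neighbours have spin $-1$, then its new spin is $-1$ with probability
\[
\phi(j)=\begin{cases}0&\text{if }j<k,\\ \frac12&\text{if }j=k,\\1&\text{if }j>k.\end{cases}
\]
Hence $(\sigma_t)$ is zero-temperature Glauber dynamics with initial density $p$; we indicate the threshold by writing $\PP_p$ and $\EE_p$. Given the clocks and marks, $\sigma_t(x)$ is a function of finitely many initial spins. This function is increasing, and it is \emph{odd}, meaning that reversing all the initial spins reverses its value.

\subsection{Results}\label{ss:results}

Our main result identifies the critical density \eqref{pc}.

\begin{thm}\label{main1}
Let $d\geq4$ be even and let $p>\frac12$. There is a constant $C=C(d,p)$ such that for all $t\geq0$,
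\[
\PP_p\bigl(\sigma_s(o)=-1\text{ for some }s\geq t\bigr)\leq Ce^{-t/4}.
\]
In particular, $\pc(\T_d)=\frac12$.
\end{thm}

To see the connection with \cite{HJY}, let $\Psi_t(p)=\PP_p(\sigma_t(o)=+1)$ be the distribution function of $X_t(o)$. If the sampled locations were independent, then $\Psi_t(p)$ would have drift $F(\Psi_t(p))$, where
\begin{equation}\label{drift}
F(y)=\sum_{i=k}^{2k-1}\binom{2k-1}{i}y^i(1-y)^{2k-1-i}-y.
\end{equation}
This polynomial has stable zeros at $0$ and $1$ and an unstable zero at $\frac12$, which suggests a single jump from $0$ to $1$. The locations are not independent, so \eqref{drift} is only a guide, but the next result confirms its prediction. It also shows that the condensate is not formed by any surviving initial location.

\begin{thm}\label{main2}
Let $d\geq4$ be even. Almost surely $X_t(x)\to\frac12$ for every vertex $x$, and for every vertex $z$ there is a finite time after which no vertex holds the location $U_z$.
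\end{thm}

Both statements contrast with the behaviour on $\T_3$, where every vertex eventually keeps one location for ever and the limit has no atoms \cite{DS}.

We next turn to finite graphs, on which the dynamics is defined in the same way.

\begin{thm}\label{main3}
Let $d\geq4$ be even and let $p>\frac12$. Run the dynamics with initial density $p$ on a uniformly random $d$-regular graph with $n$ vertices. With probability tending to $1$ as $n\to\infty$, all spins are $+1$ at all times $t\geq5\log n$.
\end{thm}

Finally, consider the synchronous process of \cite{KM}. Here all vertices update at every positive integer time, using the spins from the previous step, and ties are broken by independent fair coins.

\begin{thm}\label{main4}
Theorems \ref{main1} and \ref{main3} also hold for the synchronous process, with $t$ restricted to the integers.
\end{thm}

Our proof does not give an explicit value for $C(d,p)$. It does not decide whether $\pc(\T_d)=\frac12$ for odd $d\geq5$, and it does not apply to $\Z^d$.

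\section{Proofs}\label{sec:proofs}

We work in continuous time until Section \ref{ss:sync}. We begin by collecting the known results which we need.

If $M:V\times V\to[0,\infty]$ is invariant under the automorphisms of $\T_d$, then $M(x,z)$ depends only on the distance between $x$ and $z$, and so
\begin{equation}\label{mtp}
\sum_zM(o,z)=\sum_xM(x,o).
\end{equation}
This is the mass transport principle; see H\"aggstr\"om \cite{Haggstrom}.

Let $\sigma$ consist of independent spins with density $p$, and let $\sigma^z$ be obtained from $\sigma$ by reversing the spin at $z$. If $g$ is a two-valued function of finitely many spins, then $z$ is \emph{pivotal} for $g$ in $\sigma$ when $g(\sigma)\neq g(\sigma^z)$. This event does not depend on $\sigma(z)$, and its probability is the \emph{influence} $I_z(g)$. The following facts can be found in O'Donnell \cite[Chapters 8 and 10]{OD}. By the Margulis--Russo formula, if $g$ is increasing and not constant then
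\begin{equation}\label{russo}
\int_0^1\sum_zI_z(g)\,dp=1.
\end{equation}
Friedgut's theorem \cite{Friedgut} states that for $p_1<1$, $L<\infty$ and $\epsilon>0$ there is an integer $a$ with the following property: whenever $p\in[\frac12,p_1]$ and $g$ is $\{0,1\}$-valued with $\sum_zI_z(g)\leq L$, there is a function of at most $a$ spins within $L^2$ distance $\epsilon/2$ of $g$. We use it in the form
\begin{equation}\label{junta}
\bigl\|g-\EE_p\bigl(g\mid\sigma(z),z\in J\bigr)\bigr\|_2\leq\epsilon,\qquad\text{where }J=\{z:I_z(g)\geq\delta\},
\end{equation}
for some $\delta=\delta(p_1,L,\epsilon)>0$. To deduce this, note that the Fourier weight of $g$ on sets containing $z$ is at most $I_z(g)$. The weight on sets not contained in $J$ is therefore at most $\epsilon^2/4+a\delta$, which is less than $\epsilon^2$ for small $\delta$. We also use Harris's inequality \cite{Harris}, that increasing events are positively correlated.

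Lastly, there is $\alpha=\alpha(d)>0$ such that, with probability tending to $1$, a random $d$-regular graph on $n$ vertices has the property that
\begin{equation}\label{sparse}
\text{every set $A$ of at most $3\alpha n$ vertices spans at most $\tfrac65|A|$ edges.}
\end{equation}
This is equivalent to small sets having edge expansion at least $d-2-\frac25$; see Hoory, Linial and Wigderson \cite[Theorem 4.16]{HLW}.

\subsection{The limiting fixed-point equation}\label{ss:fixed}

For a configuration $\sigma$ and a finite set $A\subset V$, reversing all the spins in $A$ increases the number of disagreeing edges by
\[
\Delta_A(\sigma)=\sum_{x\in A}\ \sum_{y\sim x,\ y\notin A}\sigma(x)\sigma(y).
\]
We say that $\sigma$ is \emph{minimal} on a finite set $\Lambda$ if $\Delta_A(\sigma)\geq0$ for every $A\subseteq\Lambda$. A flip of the single spin at $x$ is \emph{neutral} if $\Delta_{\{x\}}(\sigma)=0$ and \emph{strict} if $\Delta_{\{x\}}(\sigma)<0$. These are exactly the flips which the dynamics can make. The first lemma shows that, when $d$ is even, any possible improvement can be detected by such flips.

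\begin{lem}\label{descent}
If $\sigma$ is not minimal on $\Lambda$, then there are distinct vertices $x_1,\dots,x_j\in\Lambda$ such that, when they are flipped in this order, the last flip is strict and the others are neutral.
\end{lem}
\begin{proof}
Take $A\subseteq\Lambda$ with $\Delta_A(\sigma)<0$. Since $A$ spans at most $|A|-1$ edges,
\[
\sum_{x\in A}\Delta_{\{x\}}(\sigma)\leq\Delta_A(\sigma)+2(|A|-1)<2|A|.
\]
Every term on the left is even, so $\Delta_{\{x_1\}}(\sigma)\leq0$ for some $x_1\in A$. If the inequality is strict we are done. Otherwise $\Delta_{A\setminus\{x_1\}}(\sigma^{x_1})=\Delta_A(\sigma)<0$, and the result follows by induction on $|A|$.
\end{proof}

The first half of the next proof is the energy argument of Nanda, Newman and Stein \cite{NNS}.

\begin{lem}\label{minimal}
For every $R$ there is a constant $C_R$, not depending on $p$, such that
\[
\sum_{t=0}^\infty\PP_p(\sigma_t\text{ is not minimal on }B_R)\leq C_R.
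\]
\end{lem}
\begin{proof}
Consider the indicator that a given edge disagrees. Its total change during $[0,t]$ is at least $-1$, and by symmetry the flips at its two endpoints contribute equally in expectation. Summing over the edges at $o$, the flips at $o$ change the number of disagreeing edges by at least $-d/2$ in expectation. A neutral flip contributes $0$ and a strict flip at most $-2$. Hence the expected number of strict flips ever made at a given vertex is at most $d/4$.

Suppose that $\sigma_t$ is not minimal on $B_R$, and take $x_1,\dots,x_j$ from Lemma \ref{descent}. With conditional probability at least some $c_R>0$, the only rings in $B_{R+1}$ during $(t,t+1]$ are at $x_1,\dots,x_j$, in this order, and each produces a flip. There is then a strict flip in $B_{R+1}$ during $(t,t+1]$. Summing over $t$ gives the result with $C_R=d|B_{R+1}|/(4c_R)$.
\end{proof}

We now express minimality as a fixed-point equation. A directed edge $e=(y,x)$ has \emph{tail} $y$ and \emph{head} $x$. Its \emph{cone} is the component containing $y$ when the edge $xy$ is deleted, and its \emph{inputs} are the $2k-1$ directed edges $(v,y)$ with $v\neq x$. We write $e'\to e$ if $e'$ is an input of $e$. Define the \emph{messages}
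\begin{equation}\label{messages}
w^0_e(\sigma)=\sigma(y),\qquad w^{r+1}_e(\sigma)=\maj\bigl(w^r_{e'}(\sigma):e'\to e\bigr).
\end{equation}
This is the min-sum algorithm for the Ising model; see M\'ezard and Montanari \cite[Chapter 14]{MM}. Every message is an increasing odd function of finitely many spins.

\begin{lem}\label{settle}
Let $\sigma$ be minimal on $B_R$.
\begin{enumerate}
\item For each edge $e$ with head $o$, the sequence $w^0_e(\sigma),\dots,w^R_e(\sigma)$ changes sign at most once.
\item If $r\leq R$ and $w^r_e(\sigma)=+1$ for all $d$ edges $e$ with head $o$, then $\sigma(o)=+1$.
\end{enumerate}
\end{lem}
\begin{proof}
For a directed edge $e$ with tail $y$, let $C^r_e$ be the part of its cone within distance $r$ of $y$. For $r\geq1$ and $s=\pm1$, consider the configurations on $C^r_e$ which equal $s$ at $y$ and agree with $\sigma$ at distance exactly $r$ from $y$. Let $H^r_e(s)$ be the least number of disagreeing edges in such a configuration, and set $h^r_e=H^r_e(-1)-H^r_e(+1)$. We claim that
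\begin{equation}\label{field}
h^r_e=\sum_{e'\to e}w^{r-1}_{e'}(\sigma),
\end{equation}
so that $h^r_e$ is an odd integer with sign $w^r_e(\sigma)$. This is clear for $r=1$. For the inductive step we have
\[
H^{r+1}_e(s)=\sum_{e'\to e}\min\bigl\{H^r_{e'}(s),\,H^r_{e'}(-s)+1\bigr\}.
\]
The input $e'$ contributes $+1$ to $h^{r+1}_e$ if $h^r_{e'}\geq1$ and $-1$ if $h^r_{e'}\leq-1$. As $h^r_{e'}$ is odd, its contribution is $w^r_{e'}(\sigma)$, which proves \eqref{field}.

Now let $e=(y,o)$ and $1\leq r\leq R$. By minimality, $H^r_e(\sigma(y))$ is attained by $\sigma$ itself. Thus $\sigma(y)h^r_e$ is the smallest possible change in the number of disagreeing edges in the cone when we reverse a subset of $C^{r-1}_e$ containing $y$. This is non-increasing in $r$. Since $\sigma(y)w^0_e(\sigma)=1$, the sequence $\sigma(y)w^r_e(\sigma)$ is non-increasing for $0\leq r\leq R$, which gives the first part.

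For the second part, make the same calculation at $o$ using all $d$ incoming edges. Among configurations on $B_{r+1}$ which agree with $\sigma$ outside $B_r$, the least number of disagreeing edges with spin $-1$ at $o$ exceeds the least number with spin $+1$ by $\sum_ew^r_e(\sigma)=d$. So $\sigma(o)=-1$ would contradict minimality.
\end{proof}

Lemmas \ref{minimal} and \ref{settle} imply that, for suitable large $t$ and $r$, the messages $w^r_e(\sigma_t)$ are close to a fixed point of the recursion \eqref{messages}. We study such approximate fixed points next.

\subsection{Condensation of approximate fixed points}\label{ss:hubs}

A \emph{rule} is a random family $f=(f_e)$ of functions $f_e:\{\pm1\}^V\to\{\pm1\}$, indexed by the directed edges, with the following two properties. Each $f_e$ is increasing, odd, and depends on finitely many spins. The law of $f$ is invariant under the automorphisms of $\T_d$, acting simultaneously on the edges and on the spins.

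We apply a rule to a configuration $\sigma$ of independent spins with density $p$, taken independently of $f$. The configuration has a \emph{defect} at $e$ if
\[
f_e(\sigma)\neq\maj\bigl(f_{e'}(\sigma):e'\to e\bigr).
\]
Write $D_f(p)$ for the probability of a defect at $e$, and set $\Psi_f(p)=\PP_p(f_e(\sigma)=+1)$. Neither depends on $e$.

\begin{thm}\label{rigid}
Let $(f^n)$ be a sequence of rules with $\int_0^1D_{f^n}(p)\,dp\to0$. Then $\Psi_{f^n}(p)\to1$ for every $p>\frac12$.
\end{thm}

In terms of locations, the threshold at which $f_e$ changes sign is one of the values $U_z$, and $\Psi_f$ is its distribution function. Given $f$, the influence of $z$ on $f_e$ is the density contributed by the vertex $z$. It therefore plays the part of the weight of a single initial vertex in \cite{HJY}, and we think of $z$ as a hub if its influence does not vanish. Which vertex is a hub may depend on both $n$ and the rule.

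The proof of Theorem \ref{rigid} takes up the rest of this subsection. Fix $p_1\in(\frac12,1)$ and set $K=2/(p_1-\frac12)$. By \eqref{russo} and Markov's inequality, the set of $p\in[\frac12,p_1]$ for which $\EE\sum_zI_z(f^n_e)\leq K$ has measure at least $1/K$. We can therefore choose $p_n\in[\frac12,p_1]$ such that, at density $p_n$,
\begin{equation}\label{choice}
\EE\sum_zI_z(f^n_e)\leq K\qquad\text{and}\qquad D_{f^n}(p_n)\to0.
\end{equation}
Since $\Psi_{f^n}$ is increasing, it is enough to show that $\Psi_{f^n}(p_n)\to1$.

From now on we work at density $p_n$ and omit $n$ from the notation. We write $\Pf$ and $\Ef$ for probability and expectation conditional on the rule, and abbreviate $I_z(f_e)$ to $I_z(e)$. An event depending on the rule holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. As $f_e$ is odd and increasing, and $p_n\geq\frac12$, we always have
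\begin{equation}\label{half}
\Pf(f_e=+1)\geq\tfrac12.
\end{equation}

Say that $\sigma$ is \emph{$(z,R)$-good} if neither $\sigma$ nor $\sigma^z$ has a defect at any edge with head in $B_R$. The reason for this definition is the following observation.
\begin{equation}\label{trace}
\begin{minipage}{0.85\textwidth}
If $\sigma$ is $(z,R)$-good, $e$ has its head in $B_R$, and $z$ is pivotal for $f_e$ in $\sigma$, then $z$ is pivotal for $f_{e'}$ in $\sigma$ for some input $e'$ of $e$.
\end{minipage}
\end{equation}
Reversing one spin changes probabilities by a factor of at most $p_1/(1-p_1)$. Hence, by \eqref{choice}, for each fixed $R$ the random variable
\[
\eta_R=\sup_z\Pf\bigl(\sigma\text{ is not $(z,R)$-good}\bigr)
\]
satisfies
\begin{equation}\label{eta}
\EE\eta_R\leq\frac{d|B_R|}{1-p_1}\,D_{f^n}(p_n)\to0.
\end{equation}

Our first aim is to show that the influence of a vertex can arrive from at most two directions. We do this by counting branch points, in the manner of Burton and Keane \cite{BK}. A vertex $x$ is an \emph{$m$-fork} of a set $A\subset V$ if there are three paths in $A$, each with $m$ edges, which start at $x$ and are otherwise disjoint.

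\begin{lem}\label{forks}
A finite set $A\subset V$ has at most $|A|/m$ vertices which are $m$-forks.
\end{lem}
\begin{proof}
Choose a root in each component of the forest induced by $A$. For every vertex with children, select one child from which the longest descending path is as long as possible. The edges to selected children partition $A$ into descending paths, each of which is a longest descending path from its first vertex. At least two of the three paths at an $m$-fork descend. So the fork has an unselected child, at which a path of the partition with at least $m$ vertices begins. Different forks give different paths.
\end{proof}

\begin{lem}\label{three}
Fix $\delta>0$ and three directed edges $e_1,e_2,e_3$ with pairwise disjoint cones. With high probability there is no vertex $z$ such that $I_z(e_i)\geq\delta$ for all $i\in\{1,2,3\}$.
\end{lem}
\begin{proof}
A path between two of the cones cannot enter the third, so the cones lie in three different branches at some vertex. By invariance we may take this vertex to be $o$. Choose $R$ such that the three tails lie in $B_R$, and fix $m\geq1$.

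Let $\sigma_{(1)},\sigma_{(2)},\sigma_{(3)}$ be independent configurations of density $p_n$, independent of the rule. For each $z$, consider the edges $e$ such that $z$ is pivotal for $f_e$ in at least one of these three configurations, and let $A_z$ be the set of vertices within distance $R$ of the tail of such an edge. By \eqref{mtp} and \eqref{choice} we have $\EE|A_o|\leq3dK|B_R|$. In particular $A_o$ is almost surely finite. Using \eqref{mtp} again, and then Lemma \ref{forks},
\begin{equation}\label{fewforks}
\sum_z\PP(o\text{ is an $m$-fork of }A_z)=\sum_x\PP(x\text{ is an $m$-fork of }A_o)\leq\frac{3dK|B_R|}{m}.
\end{equation}

Let $\mathcal E$ be the event that some $z$ has influence at least $\delta$ on all three edges. Condition on a rule in $\mathcal E$ and choose such a $z$. With conditional probability at least $\delta^3-3\eta_{R+m}$, for each $i$ the configuration $\sigma_{(i)}$ is $(z,R+m)$-good and $z$ is pivotal for $f_{e_i}$ in $\sigma_{(i)}$. In that case, applying \eqref{trace} $m$ times gives a path of length $m$ in $A_z$ which starts at the tail of $e_i$ and stays in its cone. The path from $o$ to that tail also lies in $A_z$, so $o$ is an $m$-fork of $A_z$. Comparing with \eqref{fewforks}, we get
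\[
\delta^3\,\PP(\mathcal E)\leq\frac{3dK|B_R|}{m}+3\,\EE\eta_{R+m}.
\]
The result follows on letting $n\to\infty$, using \eqref{eta}, and then letting $m\to\infty$.
\end{proof}

A \emph{chain} of length $N$ is a sequence of directed edges $e_0,\dots,e_N$ with $e_{i+1}\to e_i$ for each $i$. To be negative along a chain, the rule needs negative inputs from the side at every step. Lemma \ref{three} makes these inputs sufficiently independent for this to be unlikely.

\begin{lem}\label{chain}
Fix a chain $e_0,\dots,e_N$ with $N\geq1$. With high probability,
\[
\Pf\bigl(f_{e_i}=-1\text{ for all }0\leq i\leq N\bigr)\leq\frac{4^d}{N}.
\]
\end{lem}
\begin{proof}
For $0\leq i<N$, let $S_i$ be the set of the $d-2$ inputs of $e_i$ other than $e_{i+1}$. The edges in $\bigcup_iS_i$ have pairwise disjoint cones. Let $g_i$ be the indicator that $f_e=-1$ for some $e\in S_i$, and set $Y=\frac1N\sum_{i<N}g_i$.

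If $f_{e_i}=-1$ and there is no defect at $e_i$, then $f$ takes the value $-1$ on at least $k\geq2$ inputs of $e_i$, and so $g_i=1$. By \eqref{choice}, the conditional probability of a defect on the chain tends to $0$ in probability. It therefore suffices to show that with high probability
\begin{equation}\label{Ybound}
\Pf(Y=1)\leq\frac{2\cdot4^{d-2}}{N}.
\end{equation}

We have $I_z(g_i)\leq\sum_{e\in S_i}I_z(e)$. Fix $L$. By \eqref{choice} and Markov's inequality, with probability at least $1-NdK/L$ we have $\sum_zI_z(g_i)\leq L$ for every $i$. Set $\epsilon=(2N)^{-1/2}$, take $\delta=\delta(p_1,L,\epsilon)$ as in \eqref{junta}, and let $J_i=\{z:I_z(g_i)\geq\delta\}$. A vertex in $J_i$ has influence at least $\delta/d$ on some edge of $S_i$. Applying Lemma \ref{three} to each of the finitely many triples of edges in $\bigcup_iS_i$, we see that with high probability no vertex lies in three of the sets $J_i$.

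Condition on a rule with both of these properties, and let $\tilde g_i=\Ef(g_i\mid\sigma(z),z\in J_i)$. Each non-empty set of vertices is contained in at most two of the $J_i$, so it appears in the Fourier expansion of at most two of the $\tilde g_i$. The Cauchy--Schwarz inequality then gives
\[
\Var\Bigl(\sum_{i<N}\tilde g_i\Bigr)\leq2\sum_{i<N}\Var(\tilde g_i)\leq\frac N2,
\]
where the variances are taken under $\Pf$. Thus the average of the $\tilde g_i$ has standard deviation at most $\epsilon$. By \eqref{junta} this average is within $L^2$ distance $\epsilon$ of $Y$, so $\Var(Y)\leq4\epsilon^2=2/N$.

On the other hand, Harris's inequality and \eqref{half} give $\Pf(g_i=0)\geq2^{-(d-2)}$, and hence $\Ef Y\leq1-2^{-(d-2)}$. Chebyshev's inequality now gives \eqref{Ybound}. So \eqref{Ybound} fails with probability at most $NdK/L+o(1)$, and $L$ was arbitrary.
\end{proof}

We can now exclude hubs. By Lemma \ref{three}, a hub must act along one of at most two chains, which are determined by the rule. By Lemma \ref{chain}, a long chain is rarely able to transmit its influence.

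\begin{lem}\label{nohub}
Fix $\delta>0$ and a directed edge $e_0$. With high probability, $I_z(e_0)<\delta$ for every $z$.
\end{lem}
\begin{proof}
We may assume that $e_0$ has head $o$. Choose $N$ such that $4^d/N<(1-p_1)\delta/4$. There are $(d-1)^N$ chains of length $N$ starting with $e_0$. Each is determined by its last edge, and these last edges have pairwise disjoint cones. Set $\delta'=\frac14\delta(d-1)^{-N}$. By \eqref{eta} and Lemmas \ref{three} and \ref{chain}, with high probability the following all hold:
\begin{enumerate}
\item[(a)] $\eta_N\leq\delta/4$;
\item[(b)] no vertex has influence at least $\delta'$ on three of the last edges;
\item[(c)] the bound in Lemma \ref{chain} holds for each of these chains.
\end{enumerate}
Condition on such a rule, and suppose that $I_z(e_0)\geq\delta$. By (a) and \eqref{trace}, with probability at least $3\delta/4$ there is a chain on every edge of which $z$ is pivotal. The chains whose last edge $e_N$ has $I_z(e_N)<\delta'$ account for at most $\delta/4$ of this probability, and by (b) there are at most two others. Hence there is a single chain $e_0,\dots,e_N$ such that
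\[
\Pf(z\text{ is pivotal for all of }f_{e_0},\dots,f_{e_N})\geq\delta/4.
\]
This event is independent of $\sigma(z)$. If it occurs and $\sigma(z)=-1$, then every $f_{e_i}$ equals $-1$, since these functions are increasing. So the whole chain is negative with probability at least $(1-p_1)\delta/4$, contradicting (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $y=\Pf(f_e=+1)$, fix $L$ and $\epsilon>0$, and take $\delta=\delta(p_1,L,\epsilon)$. By \eqref{choice} and Lemma \ref{nohub}, with probability at least $1-K/L-o(1)$ the influences on $f_e$ sum to at most $L$ and are all less than $\delta$. In that case \eqref{junta} applies to the indicator of $\{f_e=+1\}$ with $J=\emptyset$, and says that $y(1-y)\leq\epsilon^2$. By \eqref{half} it follows that $y\geq1-2\epsilon^2$. Since $L$ and $\epsilon$ were arbitrary, $\Psi_{f^n}(p_n)=\EE y\to1$, as required.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} to \ref{main3}}\label{ss:main}

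Fix $p\in(\frac12,1)$, the case $p=1$ being trivial, and write $q(t)=\PP_p(\sigma_t(o)=-1)$ for the density of negative spins on $\T_d$.

\begin{lem}\label{small}
We have $\inf_tq(t)=0$.
\end{lem}
\begin{proof}
Let $b_n(t,p')=\PP_{p'}(\sigma_t\text{ is not minimal on }B_n)$. By Lemma \ref{minimal}, for each $n$ there is an integer $t_n\geq1$ such that
\[
b_n(t_n,p)+\int_0^1b_n(t_n,p')\,dp'\leq\frac1n.
\]
Let $e$ have head $o$. The first part of Lemma \ref{settle} gives
\[
\sum_{r=0}^{n-1}\int_0^1\PP_{p'}\bigl(w^r_e(\sigma_{t_n})\neq w^{r+1}_e(\sigma_{t_n})\bigr)\,dp'\leq1+n\cdot\frac1n=2,
\]
so there is some $r_n<n$ for which the corresponding term is at most $2/n$.

For every directed edge $e$, define $f^n_e$ to be the function which, for the given clocks and marks, maps the initial configuration $\sigma_0$ to $w^{r_n}_e(\sigma_{t_n})$. It is a composition of increasing odd functions of finitely many spins, and the law of the clocks and marks is invariant, so $f^n$ is a rule. By \eqref{messages}, there is a defect at $e$ exactly when $w^{r_n}_e(\sigma_{t_n})\neq w^{r_n+1}_e(\sigma_{t_n})$. Thus $\int_0^1D_{f^n}(p')\,dp'\leq2/n$, and Theorem \ref{rigid} gives $\Psi_{f^n}(p)\to1$. Finally, the second part of Lemma \ref{settle} gives
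\[
q(t_n)\leq b_n(t_n,p)+d\bigl(1-\Psi_{f^n}(p)\bigr)\to0.\qedhere
\]
\end{proof}

Once the negative spins are rare, expansion removes them quickly.

\begin{lem}\label{contract}
Let $G$ be a $d$-regular graph on $n$ vertices satisfying \eqref{sparse}, let $S$ be a set of at most $\alpha n$ vertices, and let $j_x$ be the number of neighbours of $x$ in $S$. Then $\sum_x\phi(j_x)\leq\frac34|S|$.
\end{lem}
\begin{proof}
Let $W=\{x:j_x\geq k\}$. Then $k|W|\leq d|S|$, so $|W\cup S|\leq3\alpha n$. The sum $\sum_{x\in W}j_x$ counts only edges spanned by $W\cup S$, and counts an edge twice only if it is spanned by $W\cap S$. By \eqref{sparse} it is at most $\frac65(|W|+|S|)$. Since $k\geq2$, we have $\phi(j)\leq\frac58\bigl(j-\frac65\bigr)$ for all $j\geq k$. Therefore
\[
\sum_x\phi(j_x)\leq\frac58\sum_{x\in W}\Bigl(j_x-\frac65\Bigr)\leq\frac58\cdot\frac65|S|=\frac34|S|.\qedhere
\]
\end{proof}

We transfer this bound to the tree. Let $u(t)=\EE_p\phi(j)$, where $j$ is the number of neighbours of $o$ in $\T_d$ with spin $-1$ at time $t$. Run the dynamics on a random $d$-regular graph with $n$ vertices, let $S_t$ be the set of negative spins at time $t$, and define $j_x$ using $S=S_t$. For fixed $t$, the spins at and next to a given vertex are determined by the initial spins, clocks and marks within distance $R$ of it, except on an event whose probability tends to $0$ as $R\to\infty$, uniformly in the graph. For fixed $R$, the balls of radius $R$ about two uniformly chosen vertices are disjoint trees with probability tending to $1$. Taking first and second moments, we conclude that as $n\to\infty$,
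\begin{equation}\label{local}
\frac{|S_t|}{n}\to q(t)\qquad\text{and}\qquad\frac1n\sum_x\phi(j_x)\to u(t)
\end{equation}
in $L^2$. Together with Lemma \ref{contract}, this shows that
\begin{equation}\label{treecontract}
u(t)\leq\tfrac34q(t)\qquad\text{whenever }q(t)<\alpha.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
The clock at $o$ rings at rate one, so $q'(t)=u(t)-q(t)$. By Lemma \ref{small} there is a time $t_0$ with $q(t_0)<\alpha$. By \eqref{treecontract} we have $q'\leq-q/4$ for as long as $q<\alpha$, so $q(t)\leq q(t_0)e^{-(t-t_0)/4}$ for all $t\geq t_0$. The expected number of rings at $o$ after time $t$ which result in spin $-1$ is $\int_t^\infty u(s)\,ds$. Hence for $t\geq t_0$,
\[
\PP_p\bigl(\sigma_s(o)=-1\text{ for some }s\geq t\bigr)\leq q(t)+\int_t^\infty u(s)\,ds\leq4\alpha e^{-(t-t_0)/4}.
\]
This gives the stated bound, and shows that the system almost surely fixates at $+1$. For $p\leq\frac12$, symmetry and monotonicity give $\PP_p(\sigma_t(o)=+1)\leq\frac12$ for all $t$, so fixation at $+1$ is not almost sure. Thus $\pc(\T_d)=\frac12$.
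\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Applying Theorem \ref{main1} to every rational threshold $p>\frac12$ shows that almost surely $\limsup_tX_t(x)\leq\frac12$. The symmetry $U\mapsto1-U$ gives $\liminf_tX_t(x)\geq\frac12$.

Let $N_t$ be the number of vertices holding $U_z$ at time $t$. Every vertex holds exactly one of the initial locations, which are almost surely distinct, so \eqref{mtp} gives $\EE N_t=1$. By Fatou's lemma, $\liminf N_t$ taken along the integers is almost surely finite.

Suppose that the set $A$ of vertices holding $U_z$ at time $t$ has size at most $m$. As $A$ induces a forest, it can be ordered so that each vertex has at most one later neighbour. With conditional probability at least some $c_m>0$, the only rings in or next to $A$ during $(t,t+1]$ are one at each vertex of $A$, in this order, and each vertex ignores its later neighbour if it has one. Then $N_{t+1}=0$, and the location never returns. By L\'evy's zero--one law, $N_t$ almost surely reaches $0$.
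\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix a time $T$, and let $\tau$ be the first time $t\geq T$ at which $|S_t|>\alpha n$. The drift of $|S_t|$ is $\sum_x\phi(j_x)-|S_t|$. So if the graph satisfies \eqref{sparse}, then by Lemma \ref{contract} the process
\[
e^{(t\wedge\tau-T)/4}\,|S_{t\wedge\tau}|,\qquad t\geq T,
\]
is a non-negative supermartingale. On such a graph, the probability that $\tau<\infty$ is at most $\EE|S_T|/(\alpha n)$, and the probability that $\tau=\infty$ and $S_t\neq\emptyset$ is at most $ne^{-(t-T)/4}$. Taking $t=5\log n$, averaging over the graph and using \eqref{local}, we obtain
\[
\limsup_{n\to\infty}\PP_p\bigl(S_{5\log n}\neq\emptyset\bigr)\leq\frac{q(T)}{\alpha}.
\]
By Lemma \ref{small} the right-hand side can be made arbitrarily small. The configuration with all spins $+1$ is absorbing, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main4}}\label{ss:sync}

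Define the \emph{alternating} process on $\T_d$ as follows. A fair coin chooses one of the two classes of the bipartition. This class is updated at odd times and the other at even times, and each update ignores an independent, uniformly chosen neighbour. The law of these choices is invariant under all automorphisms. Given the choices, each spin is an increasing odd function of finitely many initial spins.

We check that Lemma \ref{minimal} holds for this process. Adjacent vertices are never updated together, so the bound $d/4$ on the expected number of strict flips at a vertex is unchanged. Suppose that $\sigma_t$ is not minimal on $B_R$, and take $x_1,\dots,x_j$ from Lemma \ref{descent}. During the next $2|B_R|$ steps, prescribe the outcome of every tie in $B_{R+1}$ as follows. A vertex flips if it is the first of $x_1,\dots,x_j$ not flipped at an earlier one of these steps, and otherwise it keeps its spin. These outcomes occur with conditional probability at least $2^{-2|B_R||B_{R+1}|}$. If they do, then until a strict flip takes place in $B_{R+1}$ the configuration there follows the sequence from Lemma \ref{descent}, advancing at least once in every two steps. Since that sequence ends with a strict flip, there is a strict flip in $B_{R+1}$ within $2|B_R|$ steps. Each strict flip is counted for at most $2|B_R|$ values of $t$, so summing over $t$ proves the lemma.

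The proof of Lemma \ref{small} now applies without change to the alternating process. For $t\geq1$, the spins of the class updated at time $t$ have the same joint law in the alternating and synchronous processes, by induction on $t$. The vertex $o$ belongs to this class with probability $\frac12$. Hence the value of $q(t)$ for the synchronous process is at most twice its value for the alternating process, and Lemma \ref{small} holds for the synchronous process too.

For the synchronous process, \eqref{local} and \eqref{treecontract} hold as before, and $q(t+1)=u(t)$. So once $q(t)<\alpha$, each step multiplies $q(t)$ by at most $\frac34<e^{-1/4}$. Summing $q(s)$ over $s\geq t$ gives the bound in Theorem \ref{main1}. On a finite graph the conditional expectation of $|S_{t+1}|$ is $\sum_x\phi(j_x)$, so the process in the proof of Theorem \ref{main3} is again a supermartingale. That proof then applies with $t=\lceil5\log n\rceil$.\qed

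\section{Examples}\label{sec:examples}

We finish with some examples which show why the main steps of the proof are needed.

\subsection{Degree four}

For $d=4$ the polynomial \eqref{drift} is $F(y)=-2y^3+3y^2-y$. This is the drift of the middle-of-three model of \cite{HJY} in the limiting case where new vertices carry no weight. Its only zeros are $0$, $\frac12$ and $1$, but dependence allows the dynamics on $\T_4$ to have other stationary densities.

For instance, give each vertex one of three types $A$, $B$ and $C$, subject to the following constraints. A vertex of type $A$ has one neighbour of type $B$ and three of type $A$. A vertex of type $B$ has one of type $A$ and three of type $C$. A vertex of type $C$ has one of type $B$ and three of type $C$. Choose the type of $o$ with probabilities $\frac15$, $\frac15$ and $\frac35$, and work outwards, arranging the remaining neighbours of each vertex uniformly at random. The frequencies of ordered pairs of adjacent types are symmetric, so the resulting law is invariant. Now give spin $-1$ to the vertices of type $A$ and spin $+1$ to the rest. Every vertex agrees with at least three of its neighbours, so no spin ever changes, although the density of positive spins is $\frac45$.

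Thus Theorem \ref{main1} fails for general invariant initial laws. The example also shows that oddness is essential in Theorem \ref{rigid}. If $f_e$ is the constant function equal to the spin at the tail of $e$ in this configuration, then $f$ has every other property of a rule and has no defects, yet $\Psi_f\equiv\frac45$.

\subsection{Degree two and odd degrees}

When $d=2$ a vertex copies the location of a random neighbour, and we obtain the voter model on $\Z$. Here $\Psi_t(p)=p$ for all $t$, so there is no condensation. The results of Section \ref{ss:fixed} remain true, but the sets $S_i$ in Lemma \ref{chain} are empty and that lemma fails. Indeed, given the clocks and marks, a single initial vertex determines $\sigma_t(o)$, so there is always a hub.

When $d=2k+1$ is odd, it is Lemma \ref{descent} which fails. Take a configuration in which every vertex disagrees with exactly $k$ neighbours, so that no vertex can flip. A path of three vertices with the same spin has $3k$ disagreeing and $3k-1$ agreeing edges on its boundary, so reversing it lowers the number of disagreeing edges. The dynamics can therefore stop at configurations which are not minimal. Howard's theorem \cite{Howard} shows that for $d=3$ the conclusion of Theorem \ref{main1} is false. It would be interesting to know whether $\pc(\T_d)>\frac12$ for every odd $d$.

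\begin{thebibliography}{99}

\bibitem{ABB} G.~Amir, R.~Baldasso and N.~Beilin. Majority dynamics and the median process: connections, convergence and some new conjectures. \emph{Stochastic Process. Appl.}, 155:437--458, 2023.

\bibitem{QED} C.~An, Q.~Ye, M.~Pan and J.~Zhang. QED: an open-source multi-agent system for generating mathematical proofs on open problems. arXiv:2604.24021, 2026.

\bibitem{BK} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem{CM} P.~Caputo and F.~Martinelli. Phase ordering after a deep quench: the stochastic Ising and hard core gas models on a tree. \emph{Probab. Theory Related Fields}, 136:37--80, 2006.

\bibitem{DS} M.~Damron and A.~Sen. Zero-temperature Glauber dynamics on the 3-regular tree and the median process. \emph{Probab. Theory Related Fields}, 178:25--68, 2020.

\bibitem{FSS} L.~R. Fontes, R.~H. Schonmann and V.~Sidoravicius. Stretched exponential fixation in stochastic Ising models at zero temperature. \emph{Comm. Math. Phys.}, 228:495--518, 2002.

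\bibitem{Friedgut} E.~Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica}, 18:27--35, 1998.

\bibitem{GZ} B.~G\"artner and A.~N. Zehmakan. Majority model on random regular graphs. In \emph{LATIN 2018: Theoretical Informatics}, pages 572--583. Springer, 2018.

\bibitem{GS} R.~Gheissari and A.~Sly. Rapid phase ordering of Ising dynamics on $\Z^2$. arXiv:2605.08052, 2026.

\bibitem{Haggstrom} O.~H\"aggstr\"om. Infinite clusters in dependent automorphism invariant percolation on trees. \emph{Ann. Probab.}, 25:1423--1436, 1997.

\bibitem{Harris} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

\bibitem{HJY} J.~Haslegrave, J.~Jordan and M.~Yarrow. Condensation in preferential attachment models with location-based choice. \emph{Random Structures Algorithms}, 56:775--795, 2020. arXiv:1806.10959.

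\bibitem{HLW} S.~Hoory, N.~Linial and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 43:439--561, 2006.

\bibitem{Howard} C.~D. Howard. Zero-temperature Ising spin dynamics on the homogeneous tree of degree three. \emph{J. Appl. Probab.}, 37:736--747, 2000.

\bibitem{KM} Y.~Kanoria and A.~Montanari. Majority dynamics on trees and the dynamic cavity method. \emph{Ann. Appl. Probab.}, 21:1694--1748, 2011.

\bibitem{MM} M.~M\'ezard and A.~Montanari. \emph{Information, Physics, and Computation}. Oxford University Press, 2009.

\bibitem{Morris} R.~Morris. Zero-temperature Glauber dynamics on $\Z^d$. \emph{Probab. Theory Related Fields}, 149:417--434, 2011.

\bibitem{MNT} E.~Mossel, J.~Neeman and O.~Tamuz. Majority dynamics and aggregation of information in social networks. \emph{Auton. Agents Multi-Agent Syst.}, 28:408--429, 2014.

\bibitem{NNS} S.~Nanda, C.~M. Newman and D.~L. Stein. Dynamics of Ising spin systems at zero temperature. In \emph{On Dobrushin's Way: From Probability Theory to Statistical Physics}, pages 183--194. Amer. Math. Soc., 2000.

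\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
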